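\documentclass[12pt]{amsart}
\usepackage{geometry,amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\EZ}{\mathcal{EZ}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\oX}{\overline{X}}
\newcommand{\od}{\overline{d}}
\DeclareMathOperator{\Int}{int}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\supp}{supp}

\begin{document}
\title{Groups with $\cZ$-Structures but no $\EZ$-Structures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Bestvina's $\cZ$-structures axiomatize the boundaries of hyperbolic and CAT(0) groups. The $\EZ$-structures of Farrell and Lafont ask, in addition, that the group act on its boundary. We show that the two notions define different classes of groups: for every $n\geq5$ there is a closed aspherical $n$-manifold whose fundamental group has a $\cZ$-structure, with boundary a sphere, but no $\EZ$-structure. The examples come from a general existence theorem: every group of type F is a retract of a closed aspherical manifold group that has a $\cZ$-structure. In particular, a group with a $\cZ$-structure can have infinite asymptotic dimension and unsolvable word problem.
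\end{abstract}
\maketitle

\section{Introduction}

Bestvina \cite{Bes96} defined $\cZ$-structures in order to isolate what the boundaries of hyperbolic and CAT(0) groups have in common. Such a structure on a group $G$ consists of a contractible space $X$ on which $G$ acts geometrically, together with a well-behaved compactification $\oX$ in which the translates of each compact set become small. A torsion-free group with a $\cZ$-structure has \emph{type F}, meaning that it has a finite classifying space, and Bestvina asked whether the converse holds. His axioms do not require $G$ to act on the boundary. When the action does extend to $\oX$, one has an $\EZ$-structure in the sense of Farrell and Lafont \cite{FL05}. For torsion-free groups, this stronger condition implies the Novikov conjecture \cite{CP95,FL05}.

The standard boundaries of hyperbolic \cite{BM91}, CAT(0) and systolic \cite{OP09} groups are equivariant, but several other constructions lose equivariance. Guilbault, Moran and Tirel \cite{GMT19} obtained $\EZ$-structures on Baumslag--Solitar groups and only $\cZ$-structures on generalized Baumslag--Solitar groups. Guilbault, Moran and Schreve \cite{GMS22} closed that gap, and met a similar one for graphs of nonpositively curved manifolds. The $\cZ$-structures of Guilbault, Healy and Pietsch \cite{GHP} on semidirect products with $\Z$ are shown to be equivariant only under extra hypotheses. This raises the question of whether a group with a $\cZ$-structure always has an $\EZ$-structure. We show that it need not.

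\begin{theorem}\label{thm:main}
For every $n\geq5$ there is a closed aspherical $n$-manifold whose fundamental group $G$ admits a $\cZ$-structure $(B^n,S^{n-1})$ but no $\EZ$-structure. Moreover, $G$ does not coarsely embed in any group that admits an $\EZ$-structure.
\end{theorem}

So equivariance cannot be recovered by changing the space or the boundary, by passing to a quasi-isometric group, or by enlarging the group. The main ingredient is the following existence theorem, which says that Bestvina's question has a positive answer up to retracts.

\begin{theorem}[$\cZ$-structures up to retracts]\label{thm:retract}
Every group $P$ of type F is a retract of the fundamental group $G$ of a closed aspherical $n$-manifold, where $G$ admits a $\cZ$-structure $(B^n,S^{n-1})$. If $P$ has a finite $2$-dimensional classifying space, then $n$ can be any integer $\geq5$.
\end{theorem}

Consequently, a property that passes to retracts and holds for all groups with a $\cZ$-structure holds for all groups of type F. In contrast, an $\EZ$-structure restricts the geometry of subgroups.

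\begin{theorem}\label{thm:exp}
A group that admits an $\EZ$-structure contains no weakly embedded expander.
\end{theorem}

Theorem \ref{thm:main} follows by applying these two theorems to a group of type F that contains an expander, as constructed by Sapir \cite{Sap14}.

The proof of Theorem \ref{thm:retract} uses the idea, from \cite{GMT19} and \cite{GMS22}, of conjugating an action by a compressing homeomorphism. In the applications given there and in \cite{GHP}, the direction to be compressed comes from a commensurated or normal subgroup. Our observation is that no such relation to the rest of the group is needed. It is enough that \emph{one} covering space of the manifold be homeomorphic to $T^{n-1}\times\R$. We then show that Davis's reflection trick \cite{Dav83} can be made to produce such a cover, whatever the group $P$. Theorem \ref{thm:exp} adapts a center of mass argument that goes back to Gromov \cite{Gro00}. Dranishnikov \cite{Dra04} used that argument to show that expanders obstruct the Lipschitz cohomology approach to the Novikov conjecture for aspherical manifolds. Our version uses the fixed point property of $\oX$ and needs no manifold.

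\section{Background}

\subsection{$\cZ$-structures}

All spaces are separable and metrizable. We use two standard properties of a compact absolute retract (AR). Every map into it from a closed subset of a space extends over that space, and every self-map of it has a fixed point. A closed subset $Z$ of $\oX$ is a \emph{$\cZ$-set} if some homotopy $h_t:\oX\to\oX$ with $h_0=\operatorname{id}$ has $h_t(\oX)\cap Z=\emptyset$ for all $t>0$. For instance, the closed unit ball $B^n$ is an AR in which $S^{n-1}$ is a $\cZ$-set.

\begin{definition}\label{def:Z}
A \emph{$\cZ$-structure} on $G$ is a pair $(\oX,Z)$ such that
\begin{enumerate}
\item $\oX$ is a compact AR;
\item $Z\subseteq\oX$ is a $\cZ$-set;
\item $G$ acts on $X=\oX-Z$ properly, cocompactly, and by isometries of some proper metric; and
\item (\emph{nullity condition}) given a compact $C\subseteq X$ and an open cover of $\oX$, the set $gC$ lies in a member of the cover for all but finitely many $g\in G$.
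\end{enumerate}
It is an \emph{$\EZ$-structure} if the action extends to an action on $\oX$ by homeomorphisms.
\end{definition}

Condition (3) implies that $G$ is finitely generated. If $\od$ is any metric on $\oX$, then by Lebesgue's covering lemma (4) is equivalent to the following statement.
\begin{itemize}
\item[($\dagger$)] For each compact $C\subseteq X$ and each $\eta>0$, only finitely many $g\in G$ satisfy $\diam_{\od}(gC)\geq\eta$.
\end{itemize}

Definition \ref{def:Z} is the general one used in \cite{Dra06,GM19,GMT19}. The original definitions also ask that the action be free and that $\oX$ be finite-dimensional. The $\cZ$-structures we construct meet these extra requirements, while the $\EZ$-structures we rule out need not.

\subsection{Euclidean spaces and the reflection trick}

Manifolds may be noncompact and may have boundary, and $\Int Y$ denotes the manifold interior. Two classical recognition theorems will be needed.

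\begin{theorem}[Stallings \cite{Sta62}]\label{thm:stallings}
If $Y$ is a contractible PL manifold without boundary, of dimension $n-1\geq4$, then $Y\times\R$ is homeomorphic to $\R^n$.
\end{theorem}

\begin{theorem}[Cantrell, Doyle \cite{Can63,Doy64}; see also \cite{CKS12}]\label{thm:half}
Let $n\geq4$. An $n$-manifold with interior homeomorphic to $\R^n$ and boundary homeomorphic to $\R^{n-1}$ is homeomorphic to $\R^{n-1}\times[0,\infty)$.
\end{theorem}

A \emph{boundary connected sum} $Y_1\cup_D Y_2$ is the union of two connected PL $n$-manifolds whose intersection $D$ is a PL $(n-1)$-disk in the boundary of each. It is a PL manifold with interior $\Int Y_1\cup\Int D\cup\Int Y_2$ and fundamental group $\pi_1Y_1*\pi_1Y_2$.

We now recall the reflection trick. Let $N$ be a compact connected PL $n$-manifold with nonempty boundary, and fix a flag PL triangulation of $\partial N$. Let $W$ be the right-angled Coxeter group with a generator for each vertex, in which adjacent vertices commute. For a vertex $s$, let $N_s\subseteq\partial N$ be its closed star in the barycentric subdivision. Put
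\[
\Sigma=(W\times N)/\!\sim,\qquad (w,x)\sim(w',x)\ \text{ if }\ w^{-1}w'\in\langle s\mid x\in N_s\rangle .
\]
The image $wN$ of $\{w\}\times N$ is called a \emph{chamber}. List the elements of $W$ as $w_1=1,w_2,\ldots$ in order of nondecreasing word length, and set $\Sigma_j=w_1N\cup\cdots\cup w_jN$.

\begin{theorem}[Davis {\cite{Dav83}, \cite[Chapters 8, 10, 11]{Dav08}}]\label{thm:davis}
The space $\Sigma$ is a PL $n$-manifold without boundary, and the chambers form a locally finite cover of it. Each $\Sigma_{j+1}$ is a boundary connected sum of $\Sigma_j$ and $w_{j+1}N$. The commutator subgroup of $W$ acts freely and properly on $\Sigma$, and the quotient is a closed PL manifold that retracts onto $N$.
\end{theorem}

The disk along which $wN$ is attached is the $w$-translate of the union of those $N_s$ for which $ws$ is shorter than $w$. These vertices $s$ span a simplex, and the union is a regular neighborhood of that simplex in $\partial N$.

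\subsection{Expanders}

\begin{definition}\label{def:exp}
An \emph{expander} is a sequence of finite graphs, with vertex sets $V_k$ and $|V_k|\to\infty$, for which there are constants $\Delta$ and $h>0$ as follows. All degrees are at most $\Delta$, and every $A\subseteq V_k$ with $|A|\leq|V_k|/2$ is joined to its complement by at least $h|A|$ edges.

A \emph{weak embedding} of the expander in a finitely generated group $G$ is a sequence of maps $f_k:V_k\to G$ such that adjacent vertices have images at word distance at most $L$, with $L$ independent of $k$, and
\[
\theta_k=\max_{g\in G}\frac{|f_k^{-1}(g)|}{|V_k|}\longrightarrow0 .
\]
\end{definition}

A coarse embedding between finitely generated groups, such as the inclusion of a subgroup, is Lipschitz and has fibers of bounded size. It therefore carries weakly embedded expanders to weakly embedded expanders.

Finitely generated groups containing expanders were constructed by Gromov \cite{Gro03} and Osajda \cite{Osa20}, and they can be given recursive aspherical presentations. Sapir proved that a finitely generated group with such a presentation embeds in a group with a finite aspherical presentation. This gives the following.

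\begin{theorem}[\cite{Sap14}; see also \cite{Osa20}]\label{thm:sapir}
There is a finite aspherical $2$-complex whose fundamental group contains a weakly embedded expander.
\end{theorem}

\section{$\cZ$-structures on aspherical manifold groups}

We first build closed manifolds that are covered by $T^{n-1}\times\R$. We then show that the fundamental group of any such manifold has a $\cZ$-structure.

\subsection{Manifolds covered by $T^{n-1}\times\R$}

If $U$ is an open subset of a manifold $U'$, write $U\preceq U'$ when, for every compact $C\subseteq U$, there is a homeomorphism $U\to U'$ that fixes $C$ pointwise. The first lemma is an easy relative of Brown's monotone union theorem \cite{Bro61}.

\begin{lemma}\label{lem:union}
If a manifold $U$ is the union of open subsets $U_0\preceq U_1\preceq U_2\preceq\cdots$, then $U_0\preceq U$.
\end{lemma}

\begin{proof}
Let $C\subseteq U_0$ be compact. Choose increasing compact sets $A_j\subseteq U_0$ such that each point of $U_0$ has some $A_j$ as a neighborhood. Choose also compact sets $B_j\subseteq U_j$ whose union is $U$. We define homeomorphisms $h_j:U_0\to U_j$ and compact sets $C_j\subseteq U_0$, starting from $h_0=\operatorname{id}$ and $C_{-1}=C$. Given $h_j$, put
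\[
C_j=C_{j-1}\cup A_j\cup h_j^{-1}(B_j),
\]
and let $h_{j+1}$ be $h_j$ followed by a homeomorphism $U_j\to U_{j+1}$ that fixes $h_j(C_j)$ pointwise.

For $k\geq j$ we have $h_k=h_j$ on $C_j$. So there is a limit map $U_0\to U$ that agrees with $h_j$ on $C_j$ for each $j$. Since $A_j\subseteq C_j$, it is continuous, open and injective. Its image contains every $B_j$, and it fixes $C$.
\end{proof}

\begin{lemma}\label{lem:absorb}
Let $Y=Y_1\cup_DY_2$ be a boundary connected sum of dimension $n\geq4$. If $\Int Y_2\cong\R^n$, then $\Int Y_1\preceq\Int Y$.
\end{lemma}

\begin{proof}
Put $F=\Int D$ and $Y_i'=F\cup\Int Y_i$. Each $Y_i'$ is a manifold with boundary $F\cong\R^{n-1}$, and $\Int Y=Y_1'\cup_FY_2'$. By Theorem \ref{thm:half} we may identify $Y_2'$ with $F\times[0,\infty)$, where $F=F\times\{0\}$.

Let $C\subseteq\Int Y_1$ be compact. The boundary $F$ has an open collar in $Y_1'$. Shrinking it, by an amount that varies over $F$, we get a collar $F\times[-1,0]$ that is closed in $Y_1'$, misses $C$, and has $F\times(-1,0]$ open. Now stretch $F\times[-1,0)$ onto $F\times[-1,\infty)$ in the second coordinate, and extend by the identity. This is a homeomorphism $\Int Y_1\to\Int Y$ fixing $C$.
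\end{proof}

For a connected manifold $Y$ with a base point and a subgroup $H\leq\pi_1Y$, let $Y^H$ denote the corresponding cover. Suppose $Y_1\subseteq Y$ is a connected $\pi_1$-injective submanifold containing the base point, and $H\leq\pi_1Y_1$. We then identify $Y_1^H$ with the component of the preimage of $Y_1$ in $Y^H$ that contains the base point.

\begin{lemma}\label{lem:cover}
Let $Y=Y_1\cup_DY_2$ be a boundary connected sum of dimension $n\geq4$, where $\Int Y_1$ and $\Int Y_2$ are covered by $\R^n$. Then $\Int Y_1^H\preceq\Int Y^H$ for every $H\leq\pi_1Y_1$. In particular, $\Int Y$ is covered by $\R^n$.
\end{lemma}

\begin{proof}
Call the components of the preimages of $Y_1$ and $Y_2$ in $Y^H$ \emph{pieces}. They meet along the lifts of $D$, which are disjoint disks. Form the graph with a vertex for each piece and an edge for each lift of $D$. By van Kampen's theorem, $\pi_1Y^H$ is the free product of the fundamental groups of the pieces and of this graph. The piece $Y_1^H$ already carries all of $\pi_1Y^H=H$. So the graph is a tree, and every other piece is simply connected and hence has interior $\R^n$.

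The tree is countable. We can therefore list the pieces, beginning with $Y_1^H$, so that each initial segment of the list has connected union. Each later piece then meets the union of its predecessors in exactly one lift of $D$. The interiors of these unions exhaust $\Int Y^H$, so Lemmas \ref{lem:absorb} and \ref{lem:union} give the first assertion. The second is the case $H=1$.
\end{proof}

\begin{proposition}\label{prop:manifold}
Let $Q$ be a compact connected aspherical PL manifold of dimension $n-1\geq4$. There is a closed connected PL $n$-manifold $M$ that retracts onto a copy of $Q$ and has a covering space homeomorphic to $T^{n-1}\times\R$.
\end{proposition}

\begin{proof}
Let $\Sigma_0=T^{n-1}\times[0,1]$, with a base point in its interior, and form a boundary connected sum
\[
N=\Sigma_0\cup_D(Q\times[0,1]).
\]
Apply Theorem \ref{thm:davis} to $N$. We obtain $\Sigma_0\subseteq\Sigma_1=N\subseteq\Sigma_2\subseteq\cdots\subseteq\Sigma$, and a closed manifold $M$ that is covered by $\Sigma$ and retracts onto $N$. Since $\Sigma_0$ retracts onto the disk $D$, the manifold $N$ retracts onto $Q\times[0,1]$, and hence onto a copy of $Q$.

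The interior of $\Sigma_0$ is covered by $\R^n$, and by Theorem \ref{thm:stallings} so is the interior of $Q\times[0,1]$. By Lemma \ref{lem:cover} the same holds for $N$, and then inductively for each $\Sigma_j$. Let $H=\pi_1\Sigma_0\cong\Z^{n-1}$. All the inclusions $\Sigma_j\subseteq\Sigma_{j+1}\subseteq\Sigma$ are $\pi_1$-injective, and Lemma \ref{lem:cover} gives
\[
T^{n-1}\times(0,1)=\Int\Sigma_0^H\preceq\Int\Sigma_1^H\preceq\Int\Sigma_2^H\preceq\cdots
\]
inside $\Sigma^H$. These sets exhaust $\Sigma^H$. Indeed, any point of $\Sigma^H$ is joined to the base point by a path, and by local finiteness of the chambers this path projects into some $\Int\Sigma_j$. By Lemma \ref{lem:union}, $\Sigma^H\cong T^{n-1}\times\R$, and $\Sigma^H$ covers $M$.
\end{proof}

\subsection{An adjusted action on $\R^{n-1}\times\R$}

Let $M$ be any closed connected PL $n$-manifold covered by $T^{n-1}\times\R$, and let $G=\pi_1M$. Identify the universal cover of $M$ with $\R^n=\R^{n-1}\times\R$ so that the deck group $G$ contains the group $H=\Z^{n-1}$ of integer translations of the first factor. The other elements of $G$ need not respect the product structure. Nevertheless, $H$ alone gives enough control on the size of translates.

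Fix a closed Euclidean ball $K$ such that the $G$-translates of its interior cover $\R^n$. Write $S(r)$ for the slab $\R^{n-1}\times[-r,r]$.

\begin{lemma}\label{lem:slab}
There are numbers $0=r_0<r_1<r_2<\cdots$, with $r_{j+1}\geq2r_j+1$, such that every translate $gK$ that meets $S(r_j)$ lies in $S(r_{j+1})$ and has Euclidean diameter at most $r_{j+1}$.
\end{lemma}

\begin{proof}
Suppose $r_j$ has been chosen. The slab $S(r_j)$ is covered by the $H$-translates of the box $[0,1]^{n-1}\times[-r_j,r_j]$. By properness, only finitely many $G$-translates of $K$ meet this box. So the translates of $K$ that meet $S(r_j)$ fall into finitely many $H$-orbits. Since $H$ preserves Euclidean distance and the last coordinate, any sufficiently large $r_{j+1}$ will do.
\end{proof}

Let $\psi:[0,\infty)\to[0,\infty)$ be the homeomorphism that takes $r_j$ to $j$ and is linear on each $[r_j,r_{j+1}]$. The lengths of these intervals increase, so $\psi$ is concave. Define $\Psi:\R^{n-1}\to\R^{n-1}$ by $\Psi(0)=0$ and $\Psi(x)=\psi(|x|)\,x/|x|$ for $x\neq0$. Our compressing homeomorphism of $\R^{n-1}\times\R$ is
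\[
f(x,t)=\bigl(\Psi(x),\ \operatorname{sgn}(t)\,\psi(|t|)^2\bigr),
\]
and in the adjusted action $g\in G$ acts as $f\circ g\circ f^{-1}$.

\subsection{Nullity condition for the adjusted action}

The estimates in this subsection are an explicit case of the compression argument of \cite{GMS22}.

\begin{lemma}\label{lem:radial}
For all $x,x'\in\R^{n-1}$ we have $|\Psi(x)-\Psi(x')|\leq3\psi(|x-x'|)$.
\end{lemma}

\begin{proof}
Put $d=|x-x'|$ and $a=|x'|$. We may assume that $|x|\geq a>0$, since the case $a=0$ is clear. Let $x''=ax/|x|$. By concavity,
\[
|\Psi(x)-\Psi(x'')|=\psi(|x|)-\psi(a)\leq\psi(|x|-a)\leq\psi(d).
\]
Let $e=|x''-x'|$; if $e=0$ we are done. We have $e\leq2a$, and $e\leq d$ because projection onto a ball does not increase distances. Since $\psi(r)/r$ is nonincreasing,
\[
|\Psi(x'')-\Psi(x')|=\frac{\psi(a)}{a}\,e\leq2\psi(e/2)\leq2\psi(d).\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:sublinear}
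For $g\in G$, let $\rho(g)$ be the Euclidean distance from the origin to $f(gK)$. Then $f(gK)$ has Euclidean diameter at most $7\sqrt{\rho(g)}+14$.
\end{lemma}

\begin{proof}
Let $j\geq1$ be least such that $gK$ meets $S(r_j)$. By Lemma \ref{lem:slab}, $gK$ has diameter at most $r_{j+1}$, and
\[
r_{j-1}\leq|t|\leq r_{j+1}\qquad\text{for all }(x,t)\in gK .
\]
By Lemma \ref{lem:radial}, the projection of $f(gK)$ to $\R^{n-1}$ has diameter at most $3(j+1)$.

If $j=1$, the projection of $f(gK)$ to $\R$ lies in $[-4,4]$. If $j\geq2$, then $t$ has constant sign on the connected set $gK$, so this projection has diameter at most $(j+1)^2-(j-1)^2=4j$. In both cases its diameter is at most $4(j+1)$. Hence $f(gK)$ has diameter at most $7(j+1)$. Finally $\rho(g)\geq\psi(r_{j-1})^2=(j-1)^2$, and the bound follows.
\end{proof}

\begin{theorem}\label{thm:torus}
If a closed connected PL $n$-manifold $M$ has a covering space homeomorphic to $T^{n-1}\times\R$, then $\pi_1M$ admits a $\cZ$-structure $(B^n,S^{n-1})$.
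\end{theorem}

\begin{proof}
Let $q(y)=y/(1+|y|)$, and identify the universal cover of $M$ with $\Int B^n$ by the homeomorphism $q\circ f$. The action of $G$ is free, proper and cocompact, and it preserves the lift of a length metric on $M$. So only ($\dagger$) needs to be checked, and we use the Euclidean metric on $B^n$. The triangle inequality gives $|q(y)-q(y')|\leq2|y-y'|/(1+|y|)$. By Lemma \ref{lem:sublinear},
\[
\diam qf(gK)\leq\frac{14\sqrt{\rho(g)}+28}{1+\rho(g)} .
\]
By properness, only finitely many $g$ have $\rho(g)$ below any given bound. This proves ($\dagger$) for $K$.

An arbitrary compact set $C$ lies in a connected finite union $a_1K\cup\cdots\cup a_lK$ with $a_i\in G$. By connectedness, $\diam qf(gC)\leq\sum_i\diam qf(ga_iK)$. So ($\dagger$) holds for $C$ as well.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:retract}]
Embed a finite simplicial classifying space for $P$ in some $\R^{n-1}$ with $n\geq5$, and let $Q$ be a regular neighborhood of it. Proposition \ref{prop:manifold} gives a closed manifold $M$ whose fundamental group retracts onto $\pi_1Q=P$. It is aspherical because it is covered by $\R^n$, and Theorem \ref{thm:torus} supplies the $\cZ$-structure.

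Suppose now that the classifying space is a finite $2$-complex. It is then homotopy equivalent to a compact $4$-dimensional handlebody, with one handle for each cell. For any $n\geq5$ we may take $Q$ to be the product of this handlebody with $[0,1]^{n-5}$.
\end{proof}

\begin{corollary}\label{cor:wild}
There is a torsion-free group with a $\cZ$-structure $(B^5,S^4)$ that has unsolvable word problem, has infinite asymptotic dimension, and does not coarsely embed in Hilbert space.
\end{corollary}

\begin{proof}
Collins and Miller \cite{CM99} constructed a finite aspherical $2$-complex whose fundamental group has unsolvable word problem. Take its wedge with the complex of Theorem \ref{thm:sapir}, and apply Theorem \ref{thm:retract} with $n=5$. Solvability of the word problem passes to finitely generated subgroups, which gives the first property. A weakly embedded expander rules out a coarse embedding in Hilbert space, and hence also finite asymptotic dimension; see \cite{Gro03,NY12}.
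\end{proof}

\section{$\EZ$-structures and expanders}

We complete the proof of Theorem \ref{thm:main} by proving Theorem \ref{thm:exp}. Throughout this section $(\oX,Z)$ is an $\EZ$-structure on a group $G$, and $\od$ is a metric on $\oX$ of diameter at most $1$. Balls and diameters refer to $\od$, and balls are open.

The idea is as follows. By the nullity condition, most edges of an expander look short in $\oX$, however the expander is translated. Expansion then forces most of its vertices to cluster around a single point near $Z$. The next lemma shows that no finite set behaves in this way under every translation.

\begin{lemma}\label{lem:center}
There are $\delta>0$ and a compact set $K'\subseteq X$ with the following property. For every nonempty finite set $V$ and every map $y:V\to X$, there is $g\in G$ such that either
\begin{enumerate}
\item[(a)] $g\,y(v)\in K'$ for more than half of the $v\in V$, or
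\item[(b)] no ball of radius $\delta$ in $\oX$ contains $g\,y(v)$ for more than half of the $v\in V$.
\end{enumerate}
\end{lemma}

\begin{proof}
\emph{Step 1: The constants.} Since $\oX$ is an AR, there is a continuous map $E:\oX\times\oX\times[0,1]\to\oX$ with
\[
E(p,p',0)=p,\qquad E(p,p',1)=p',\qquad E(p,p,t)=p .
\]
For $g\in G$, the map $E_g(p,p',t)=g^{-1}E(gp,gp',t)$ has the same properties.

Choose a compact set $K\subseteq X$ with $GK=X$, and a continuous, compactly supported $\lambda:X\to[0,1]$ that equals $1$ on $K$. The set
\[
S=\{s\in G\mid s(\supp\lambda)\cap\supp\lambda\neq\emptyset\}
\]
is finite and symmetric, and it contains $1$. Choose $\epsilon>0$ so that the closed $2\epsilon$-neighborhood $K'$ of $K$ in $\oX$ misses $Z$. Then $K'$ is a compact subset of $X$.

There is $\eta>0$ with the following property.
\begin{itemize}
\item[($*$)] Start from a point $p_0\in\oX$ and apply at most $|S|$ operations of the form $p\mapsto E_s(p,p',t)$, each with $s\in S$, $t\in[0,1]$ and $\od(p',p_0)<\eta$. Then the result is within $\epsilon$ of $p_0$.
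\end{itemize}
Indeed, there are only finitely many possible sequences of elements $s$. For each of them, the result is a uniformly continuous function of $p_0$, the points $p'$ and the parameters $t$, and it equals $p_0$ when every $p'$ equals $p_0$.

Finally, each $s\in S$ is uniformly continuous on $\oX$. So we may choose $0<\delta\leq\epsilon$ such that
\begin{equation}\label{eq:delta}
\od(p,p')<\delta\quad\Longrightarrow\quad\od(sp,sp')<\eta/2\ \text{ for all }s\in S .
\end{equation}

\emph{Step 2: A self-map of $\oX$.} Let $y:V\to X$ be given, and suppose that (b) fails for every $g\in G$. List the elements of $G$ as $g_1,g_2,\ldots$. For each $i$ there is a point $c_i\in\oX$ such that
\[
A_i=\{v\in V\mid\od(g_i\,y(v),\,g_ic_i)<\delta\}
\]
contains more than half of $V$. Fix a point $c\in y(V)$. By ($\dagger$), the set $g_i\,y(V)$ has diameter less than $\delta$ for all but finitely many $i$. For those $i$ we choose $c_i=c$.

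Define continuous maps $\phi_i:X\to\oX$ by
\[
\phi_0(x)=c,\qquad\phi_i(x)=E_{g_i}\bigl(\phi_{i-1}(x),\,c_i,\,\lambda(g_ix)\bigr).
\]
Then $\phi_i=\phi_{i-1}$ outside $g_i^{-1}\supp\lambda$, and these compact sets form a locally finite family. So the sequence is locally eventually constant and has a continuous limit $\phi:X\to\oX$. Outside the finitely many sets $g_i^{-1}\supp\lambda$ for which $c_i\neq c$, we have $\phi=c$. Hence $\phi$ extends continuously to $\oX$ by sending $Z$ to $c$.

\emph{Step 3: The fixed point.} The extended map has a fixed point $x$, and $x\in X$ because $c\notin Z$. Choose $i$ with $g_ix\in K$. We show that (a) holds for $g_i$.

Since $\lambda(g_ix)=1$, we have $\phi_i(x)=c_i$. After stage $i$, the value $\phi_j(x)$ can change only when $\lambda(g_jx)>0$. For such a $j$, the element $s=g_jg_i^{-1}$ lies in $S$, so there are at most $|S|$ such indices. Moreover,
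\[
g_i\phi_j(x)=E_s\bigl(g_i\phi_{j-1}(x),\,g_ic_j,\,\lambda(g_jx)\bigr).
\]
The sets $A_i$ and $A_j$ each contain more than half of $V$, so they share an element $v$. Applying \eqref{eq:delta} with $s^{-1}$ and with $1$ gives
\[
\od(g_ic_j,g_ic_i)\leq\od\bigl(s^{-1}g_jc_j,\,s^{-1}g_j\,y(v)\bigr)+\od\bigl(g_i\,y(v),\,g_ic_i\bigr)<\eta .
\]
By ($*$), with $p_0=g_ic_i$, the point $g_i\phi(x)=g_ix\in K$ is within $\epsilon$ of $g_ic_i$. So for every $v\in A_i$, the point $g_i\,y(v)$ is within $\epsilon+\delta\leq2\epsilon$ of $K$, and therefore lies in $K'$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:exp}]
Suppose $f_k:V_k\to G$ is a weak embedding of an expander, with $\Delta$, $h$, $L$ and $\theta_k$ as in Definition \ref{def:exp}. For each finite $F\subseteq G$ and each $g\in G$,
\begin{equation}\label{eq:few}
\bigl|\{v\in V_k\mid gf_k(v)\in F\}\bigr|\leq|F|\,\theta_k\,|V_k| .
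\end{equation}
Fix $x_0\in X$, and let $\delta$ and $K'$ be as in Lemma \ref{lem:center}. Cover $\oX$ by finitely many balls of radius $\delta/2$, say $m$ of them.

Apply the lemma to the map $y(v)=f_k(v)x_0$. The set $\{a\in G\mid ax_0\in K'\}$ is finite, so \eqref{eq:few} excludes alternative (a) when $k$ is large. For such a $k$, let $g$ satisfy (b). One of our $m$ balls, with center $z$ say, contains $g\,y(v)$ for at least $|V_k|/m$ vertices $v$. Put $u(v)=\od(g\,y(v),z)$.

For $\delta/2\leq r\leq\delta$, the set $\{v\mid u(v)<r\}$ has between $|V_k|/m$ and $|V_k|/2$ elements. So at least $h|V_k|/m$ edges leave it. An edge $vw$ leaves this set only when $r$ lies between $u(v)$ and $u(w)$. Integrating over $r$ gives
\begin{equation}\label{eq:lower}
\sum_{\text{edges }vw}|u(v)-u(w)|\geq\frac{h\delta}{2m}\,|V_k| .
\end{equation}

For an upper bound, let $C$ be the finite set of points $ax_0$ with $a$ of word length at most $L$. If $vw$ is an edge, then $g\,y(v)$ and $g\,y(w)$ both lie in $gf_k(v)C$. Given $\tau>0$, the set $F=\{a\in G\mid\diam(aC)\geq\tau\}$ is finite by ($\dagger$), and it does not depend on $k$. An edge with an endpoint $v$ such that $gf_k(v)\notin F$ contributes less than $\tau$ to the sum in \eqref{eq:lower}. By \eqref{eq:few} there are at most $\Delta|F|\theta_k|V_k|$ other edges, and each contributes at most $1$. Hence
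\[
\frac{h\delta}{2m}\leq\Delta\tau+\Delta|F|\,\theta_k
\]
for all large $k$. Letting $k\to\infty$ and then $\tau\to0$ gives a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $P$ be the group of Theorem \ref{thm:sapir}, and let $n\geq5$. By Theorem \ref{thm:retract}, $P$ is a subgroup of the fundamental group $G$ of a closed aspherical $n$-manifold, where $G$ has a $\cZ$-structure $(B^n,S^{n-1})$. Every finitely generated group in which $G$ coarsely embeds, including $G$ itself, contains a weakly embedded expander. By Theorem \ref{thm:exp}, no such group admits an $\EZ$-structure.
\end{proof}

\begin{remark}
The Novikov conjecture passes to retracts, by naturality of the assembly map. By Theorem \ref{thm:retract}, removing the equivariance hypothesis from the theorem of \cite{CP95,FL05} is therefore equivalent to proving the conjecture for all groups of type F.
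\end{remark}

\begin{remark}
The obstruction in Theorem \ref{thm:exp} is a quasi-isometry invariant. So it does not decide whether a group of type F that is quasi-isometric to a group with an $\EZ$-structure must have one itself. Our methods also leave open whether Theorem \ref{thm:main} holds for $n=4$, and whether a group of finite asymptotic dimension can have a $\cZ$-structure but no $\EZ$-structure.
\end{remark}

\end{document}
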